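\documentclass[aps,prl,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\dist}{\operatorname{dist}}
\begin{document}

\title{Charge gap of the exciton fluid in double quantum well structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the exciton fluid in a symmetric double quantum well with a
large layer separation $d$ is an insulator. The many-body Hamiltonian, with
unscreened Coulomb forces, is treated without approximation. A net charge $Q$
costs at least $c|Q|e^2/\varepsilon d$, with $c>0$ independent of the size of
the sample, and the density matrices of each layer decay exponentially. The
pair density may be any fixed multiple of $1/d^2$ once $d$ is large enough.
Confinement, disorder and magnetic field are arbitrary if the two layers share
them. We apply the result to an exciton droplet held in a cavity.
\end{abstract}

\maketitle

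A neutral fluid of electrons and holes can become an insulator by pairing, as
Keldysh and Kopaev found in mean-field theory (MFT) \cite{KK}. Placing the two
species in separate layers makes such a fluid long lived \cite{LY}. Zhu,
Littlewood, Hybertsen and Rice \cite{ZLHR} solved the MFT numerically for a
double quantum well. They concluded that charged excitations are gapped at
every density, and proposed to collect a dense droplet in a cavity where one
well is widened. Later work has included screening \cite{screen}, and quantum
Monte Carlo calculations have estimated the phase diagram and the gap for up
to about a hundred pairs \cite{QMC}. Charge incompressibility has been
measured in atomic double layers \cite{expt}. The calculations, however, all
rest on a trial state or on a choice of diagrams. The rigorous results concern
four particles \cite{MF} or the BCS functional \cite{HS}.

To our knowledge, it has not been shown at any positive density that the gap
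of the exact Hamiltonian survives in the thermodynamic limit. There is no
neutral gap around which to perturb. A large sample contains a macroscopic
number of virtually broken pairs, among which one extra carrier has to be
found, and the Coulomb force couples that carrier to the whole sample. Lieb's
reflection argument \cite{Lieb} shows only that the gap is not negative. The
closest results are for lattice models with on-site forces, where Peierls
arguments for world lines give a gap for hard-core bosons in a staggered
potential \cite{ALSSY} and, very recently, for the Hubbard model
\cite{Hubbard}.

Here we prove the existence of the gap for the Coulomb double layer with equal
masses and large separation. We also use a Peierls argument in space and
imaginary time. The new step is to bound the weight of any set of defects in
operator norm, relative to the exact and unknown ground state energy. This
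controls both the fermion signs and the long range of the force. It also makes
it unnecessary to know whether the neutral state is a superfluid, a crystal or
a glass.

We use the atomic units of Ref.~\cite{ZLHR}, in which $\hbar$,
$e^2/\varepsilon$ and the common mass of the carriers equal one. The electrons
and the holes move in two planes a distance $d$ apart, in a bounded open
region $\Omega$ with hard walls:
\begin{equation}
H=\sum_{i\in e}h_i+\sum_{j\in h}\bar h_j
+\sum_{\text{like pairs}}\frac1{|x_i-x_j|}
-\sum_{i\in e,\,j\in h}\frac1{\sqrt{|x_i-x_j|^2+d^2}} .
\end{equation}
Here $h=\frac12(-i\nabla+\vec{\cal A})^2+V$, and $\bar h$ is its complex
conjugate. The potentials $V$ and $\vec{\cal A}$ are arbitrary bounded real
functions. Both species are fermions with the same finite number of spin or
valley states. Let $\epsilon_0$ be the lowest eigenvalue of $h$, $E(N_e,N_h)$
that of $H$, and $\mu$ the chemical potential of a pair. The lowest free
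energy at net charge $Q$ is
\begin{equation}
F_Q=\min_{N_e-N_h=Q}\bigl[E(N_e,N_h)-\tfrac12\mu(N_e+N_h)\bigr].
\end{equation}

Our result is the following. There is an absolute constant $C_0$ such that, if
$\nu\ge1$, $c=\exp(-C_0\nu^8)$, and
\begin{equation}
d\ge 1/c,\qquad \mu\le2\epsilon_0+(2\nu-1)/d,
\label{hyp}
\end{equation}
then for every $\Omega$, $V$, $\vec{\cal A}$ and $Q$,
\begin{equation}
F_Q-F_0\ge c\,|Q|/d .
\label{gap}
\end{equation}
Moreover, every normalized ground state $\Psi$ obeys, for every $m\ge1$,
\begin{equation}
\bigl|\langle\Psi|a^\dagger(f_1)\cdots a^\dagger(f_m)\,
a(g_m)\cdots a(g_1)|\Psi\rangle\bigr|\le e^{-cr/\sqrt d}.
\label{decay}
\end{equation}
In Eq.~\ref{decay} all the operators belong to one layer. The normalized
orbitals $f_i$ are supported in one set of diameter at most $d$, the $g_i$ in
another, and the two sets are a distance $r\ge100d$ apart. The parameter $\nu$
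measures the compression of the fluid; we shall see that it allows pair
densities of order $\nu/d^2$.

The proof has four steps. We derive local energy inequalities, show that a net
charge forces a chain of defects through imaginary time, bound the weight of
the defects, and sum over them. From now on lengths are measured in units of
$d$ and energies in units of $1/d$, so that $\hbar$ is replaced by
$\eta=d^{-1/2}$. Absolute constants are written $C$, and ``small $\eta$''
always means $\eta\le\exp(-C\nu^8)$.

We start by rearranging the Coulomb energy. Let $G(x)=(1+x^2)^{-1/2}$, whose
Fourier transform $\hat G=2\pi e^{-q}/q$ is positive, and let $w=1/|x|-G$,
which is positive and decreasing. Give the electrons and holes signs
$\sigma_j=\pm1$, and write $\rho=\sum_j\sigma_j\delta_{x_j}$ and
$\rho(u)=\sum_j\sigma_ju(x_j)$. Then
\begin{equation}
K\equiv H-\tfrac12\mu(N_e+N_h)=\sum_j\tilde h_j+W+D(\rho),\qquad
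D(\rho)=\frac12\int\!\frac{d^2q}{(2\pi)^2}\,\hat G\,|\hat\rho|^2 .
\label{K}
\end{equation}
Here $W$ is the sum of $w$ over like pairs. The one-body operator $\tilde h$
includes $-\mu/2$ and a term $-\frac12$ that cancels the self-energy in $D$,
so Eq.~\ref{hyp} says that $\tilde h\ge-\nu$. Since $W$ grows quadratically
with the particle number in a bounded region, the minima $F_Q$ are attained.

An external charge $f$ cannot lower the energy: for real $f$ with
$D(f)<\infty$, and for all $N_e$ and $N_h$,
\begin{equation}
K-D(\rho)+D(\rho+f)\ge F_0 .
\label{GD}
\end{equation}
This is Gaussian domination, and the argument is known \cite{Lieb,GD}. Regard
a normalized wavefunction as the kernel of an operator $\psi$ from the hole
space to the electron space. Its intralayer energy is
${\rm Tr}\,K_1|\psi^\dagger|^2+{\rm Tr}\,K_1|\psi|^2$, where $K_1$ is
$\sum\tilde h+W$ for the electron layer. The expectation of $D(\rho+f)$ is a
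positive superposition of Hilbert-Schmidt norms
$\|(B+\beta)\psi-\psi B\|^2$, where $B=\sum\cos q\cdot x_j$ or
$\sum\sin q\cdot x_j$ in one layer, and $\beta$ is real. For Hermitian $B$ and
$B'$,
\[
\|B'\psi-\psi B\|^2\ge\tfrac12\|[B',|\psi^\dagger|]\|^2
+\tfrac12\|[B,|\psi|]\|^2 .
\]
Indeed, if $\psi=\sum s_i|u_i\rangle\langle v_i|$ is the singular value
decomposition, the difference of the two sides is
$\sum s_is_j|\langle u_i|B'|u_j\rangle-\langle v_i|B|v_j\rangle|^2$. The
constant $\beta$ drops out of the commutator. Thus the left side of
Eq.~\ref{GD} is at least the mean of $K$ in the two neutral states $|\psi|$
and $|\psi^\dagger|$, which proves it.

We need a version in which some particles are distinguishable. Fix $N_e$ and
$N_h$, and let $L=K-F_0$ act on functions of labelled particles. For a set $A$
of labels, let ${\cal H}_A$ consist of the functions antisymmetric in the like
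particles outside $A$. The physical space is ${\cal H}_\emptyset$. Write
$D(\rho)=D(\rho-f)+\rho(G*f)-D(f)$ and use $\tilde h_j\ge-\nu$ for $j\in A$.
Then freeze the particles of $A$ and treat them as part of the external charge
in Eq.~\ref{GD}. We obtain
\begin{equation}
L_A\equiv L+\nu|A|\ \ge\ W_A+\rho(G*f)-D(f)\qquad\text{on }{\cal H}_A ,
\label{marked}
\end{equation}
where $W_A$ contains the pairs with a member in $A$. In particular
$L_A\ge0$ there.

This inequality limits the local density. Tile the plane with unit squares,
called cells. For a finite set $Z$ of cells put
$N_Z=\sum_je^{-\dist(x_j,Z)}$, and note that $|\nabla N_Z|^2\le N_Z$, the
gradient being taken in all coordinates. We claim that
\begin{equation}
N_Z\le L_A+C_1|Z|\qquad\text{on }{\cal H}_A,\qquad C_1=C\nu^2\ge1 .
\label{number}
\end{equation}
Let $p_j=\frac12e^{-\dist(x_j,Z)}$, and for each set $A'$ of labels let
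$\chi_{A'}^2=\prod_{j\in A'}p_j\prod_{j\notin A'}(1-p_j)$. These squares sum
to one, so the IMS formula \cite{IMS} gives
$L=\sum\chi_{A'}L\chi_{A'}-\frac12\eta^2\sum|\nabla\chi_{A'}|^2$. The last
term is at most $\frac14\sum p_j$ in size. Since $\chi_{A'}$ maps
${\cal H}_A$ into ${\cal H}_{A\cup A'}$, we may apply Eq.~\ref{marked} with
$f=0$. A pair $ij$ meets $A'$ with probability at least $(p_i+p_j)/2$, and
therefore
\[
L_A\ge\sum_ip_i\Bigl[\tfrac12\sum_{j\text{ like }i,\ j\ne i}w(x_i-x_j)
-\nu-1\Bigr].
\]
The bracket is at least 2 unless the cell of particle $i$ holds fewer than
$1+2(\nu+3)/w(\sqrt2)$ carriers of its kind. Each cell thus has at most $C\nu$
exceptional particles, for which the bracket falls short of 2 by at most
$\nu+3$. The maxima of $e^{-\dist(x,Z)}$ over the cells sum to at most $C|Z|$.
This proves Eq.~\ref{number}.

We now fix the parameters, all of which depend on $\nu$ alone:
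\begin{equation}
\begin{gathered}
M=\lceil2C_1\rceil+4,\quad \delta=\frac1{12M},\quad
\kappa=\frac1{8C_1},\quad \zeta=\frac{\kappa\delta}{100},\\
\lambda=\frac{e^{-1/\zeta^2}}{32},\quad
s=\frac{\delta}{2\nu+2C_1+3},\quad \gamma=\frac{s\lambda}8 .
\end{gathered}
\end{equation}
Since $1/\zeta\le C\nu^4$, each of them is at least $\exp(-C\nu^8)$. The
energy inequalities will be used in the form
\begin{equation}
Y+\tfrac32|\nabla Y|^2\le\tfrac12L_A+y\qquad\text{on every }{\cal H}_A .
\label{adm}
\end{equation}
By Eq.~\ref{number}, this holds for
\begin{equation}
Y=N_Z/4,\qquad y=C_1|Z|/2 .
\label{Y1}
\end{equation}
It also holds for
\begin{equation}
Y=\lambda\rho(\phi),\qquad y=\lambda|Z|/2,
\label{Y2}
\end{equation}
whenever $|\phi|\le1$, $|\nabla\phi|\le2/\delta$, and $\phi$ vanishes farther
than 2 from $Z$.

To verify the second case, let $u$ be $\phi$ convolved with a normalized
Gaussian of variance $\zeta^2$ in each coordinate. Within distance 3 of $Z$ we
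have $|u-\phi|\le2\sqrt2\,\zeta/\delta$. At a distance $R>3$ we have
$|u-\phi|\le e^{-(R-2)^2/2\zeta^2}$. Hence
$|u-\phi|\le\kappa e^{-\dist(x,Z)}$ everywhere. Also
$\frac32|\nabla Y|^2\le45\lambda^2\delta^{-2}N_Z\le\lambda\kappa N_Z$. Define
$f$ by $G*f=4\lambda u$. From $qe^{q-\zeta^2q^2}\le e^{1/\zeta^2}$ and
$\int\phi^2\le25|Z|$ we get
$D(f)\le32\lambda^2e^{1/\zeta^2}|Z|=\lambda|Z|$. Eqs.~\ref{marked} and
\ref{number} now give
\[
Y+\tfrac32|\nabla Y|^2\le\lambda\rho(u)+2\lambda\kappa N_Z
\le\tfrac14(L_A+\lambda|Z|)+2\lambda\kappa(L_A+C_1|Z|),
\]
which implies Eq.~\ref{adm}.

The second step is geometrical. Divide the cells into squares of side
$\delta$, called pixels. Two cells, or two pixels, \emph{touch} if their
closures meet. Separations counted in cells or in pixels refer to the maximum
norm. A \emph{cluster} is a maximal set of particles connected through
touching pixels, and its \emph{home} is the cell of its lexicographically
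first pixel. A \emph{history} specifies the pixel of every labelled particle
at the times $t=0,\dots,\tau$, where $\tau\ge2$. At each time $t<\tau$ it may
have three kinds of \emph{defect}:
\begin{itemize}
\item a \emph{crowd} of level $k=1,2,\dots$ in the cell $z$, if $z$ holds more
than $kM$ particles;
\item a \emph{charge} in $z$, if $z$ is the home of a charged cluster of at
most $4M$ particles;
\item a \emph{jump} from a pixel $\alpha$ to a pixel $\beta$ not touching it,
if some particle is in $\alpha$ at time $t$ and in $\beta$ at time $t+1$.
\end{itemize}
Charges and jumps have level 1. The \emph{feet} of a defect are its cell $z$,
or the cells of $\alpha$ and $\beta$. Two defects are \emph{adjacent} if their
times differ by at most 1, their levels differ by at most 1, and they have
feet at most 5 cells apart. For a jump $b$ let
$r_b=\dist(\alpha_b,\beta_b)\ge\delta$, and for other defects let $r_b=0$. The
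length of a set $S$ of defects is $\ell(S)=\sum_{b\in S}(1+r_b)$. Certain
defects will be designated as roots, and $S^*$ denotes the union of the
connected components of $S$ that contain a root.

Take the roots to be all defects at time 0. We claim that the set $\omega$ of
defects of any history with net charge $Q$ satisfies
\begin{equation}
\ell(\omega^*)\ge\tau|Q|/10M .
\label{length}
\end{equation}
Observe first that at a time $t<\tau$ each particle of a charged cluster has a
\emph{witness}: a charge, or a crowd of level 1, at that time, whose cell
touches the cell of the particle. If the cluster has at most $4M$ particles,
its home provides one. Otherwise the particle belongs to a connected set of
$4M+1$ particles. These lie in a $2\times2$ block of cells, one of which is
crowded.

Next consider a step from $t$ to $t+1<\tau$. Join two particles if their
pixels touch at either time, and call the connected components \emph{groups}.
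Any two witnesses of particles in one group are connected within $\omega$. To
see this, take a simple path between the two particles, and cut it at the
jumping particles into runs of particles that do not jump. Successive members
of a run are at most 3 pixels apart at time $t$. At each end of a run there is
a jump or one of the two witnesses. If the run has at most $4M$ members, these
two defects have feet at most 4 cells apart and are adjacent. In a longer run,
every $4M+1$ successive members lie in a $2\times2$ block, which contains a
crowd. Successive crowds obtained in this way are at most 2 cells apart, and
the first and last are at most 3 cells from the defects at the ends. This
gives the required chain.

Call two charged clusters \emph{linked} if they lie in a common group.
Consider those joined by a sequence of links to a charged cluster at time 0.
All their witnesses belong to $\omega^*$. A group is a union of clusters at
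time $t$, and also at time $t+1$, with the same total charge. Either all or
none of its charged clusters are among those considered. The clusters
considered therefore have total charge $Q$ at every time, and contain at least
$|Q|$ particles. If $\omega^*$ has $k_t$ defects at time $t$, these particles
lie in at most $9k_t$ cells, each touching a witness. Such a cell holds at
most $M$ particles plus $M$ for each of its crowds, and these crowds belong to
$\omega^*$. Hence $|Q|\le10Mk_t$, and Eq.~\ref{length} follows.

The third step assigns weights to the defects. Let $T=e^{-sL/\eta}$, and let
$P_\xi$ project on an assignment $\xi$ of pixels to the labelled particles.
For a set $S$ of defects at one time, let $T[S]$ be the sum of
$P_{\xi'}TP_\xi$ over those steps $\xi\to\xi'$ in which all the defects of $S$
occur. Other defects may occur as well. This operator preserves the physical
space, and we show that its norm there obeys
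\begin{equation}
\|T[S]\|\le e^{-\gamma\ell(S)/\eta}
\label{onestep}
\end{equation}
for small $\eta$. Write $T[S]=T[J]P$, where $J$ is the set of jumps in $S$ and
$P$ projects on the presence of its crowds and charges. The main estimate is
that, for $Y$ and $y$ as in Eq.~\ref{Y1} or Eq.~\ref{Y2},
\begin{equation}
\|T[J]\,e^{sY/\eta}\|\le e^{sy/\eta}\prod_{b\in J}e^{-r_b/4\eta}.
\label{jumps}
\end{equation}

To prove Eq.~\ref{jumps}, use inclusion and exclusion on the particles that
make each jump:
\[
T[J]=\sum_{\{A_b\}}(-1)^{|A|-|J|}\,\Pi'\,T\,\Pi .
\]
The $A_b$ are disjoint nonempty sets of labels, with sizes $m_b$ and union
$A$. The projection $\Pi$ places the particles of each $A_b$ in $\alpha_b$,
and $\Pi'$ places them in $\beta_b$. Both map the physical space into
${\cal H}_A$, where we estimate $T$ by the method of exponential weights
\cite{Davies}. Let $N_J$ be $N_Z$ for the set of feet of $J$, which has at
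most $2|A|$ cells. For $0\le\theta\le1$ put
\[
\Phi_\theta=\sum_b\sum_{j\in A_b}\dist(x_j,\alpha_b)
-(1-\theta)sY+\tfrac18(2\theta-1)sN_J .
\]
If $\psi\in{\cal H}_A$, then
$\psi_\theta=e^{\Phi_\theta/\eta}e^{-\theta sL/\eta}e^{-\Phi_0/\eta}\psi$
stays in ${\cal H}_A$, and
\[
\frac\eta2\frac{d}{d\theta}\|\psi_\theta\|^2
=s\,\langle\psi_\theta|\,Y+\tfrac14N_J+\tfrac12|\nabla\Phi_\theta|^2-L\,
|\psi_\theta\rangle .
\]
This identity holds for any vector potential. We have
$\frac12|\nabla\Phi_\theta|^2\le\frac32(|A|+|\nabla Y|^2+N_J/64)$. By
Eq.~\ref{adm} and one half of Eq.~\ref{number}, the operator on the right is
at most $y+(\nu+C_1+\frac32)|A|$. With our choice of $s$,
\[
\|e^{\Phi_1/\eta}\,T\,e^{-\Phi_0/\eta}\|_{{\cal H}_A}
\le e^{(sy+\delta|A|/2)/\eta}.
\]
The first term of $\Phi_\theta$ vanishes on the range of $\Pi$. On the range
of $\Pi'$ it is at least $\Lambda\equiv\sum_bm_br_b\ge\delta|A|$. For physical
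states $\psi$ and $\psi'$ it follows that
\begin{equation}
|\langle\psi'|\Pi'T\Pi\,e^{sY/\eta}|\psi\rangle|\le
e^{(sy-\Lambda/2)/\eta}\,
\|\Pi'e^{-sN_J/8\eta}\psi'\|\,\|\Pi e^{-sN_J/8\eta}\psi\| .
\label{term}
\end{equation}

We must still sum over the labels. Let $n_\alpha$ be the occupation of a
pixel. For fixed sizes $m_b$, the inequality
$\binom nm\le\exp(mr+ne^{-r})$ gives
\[
\sum_{\{A_b\}}\Pi\le\prod_b\binom{n_{\alpha_b}}{m_b}
\le\exp\bigl(\Lambda+C\delta^{-2}N_J\bigr),
\]
because $\sum_\beta e^{-\dist(\alpha,\beta)}\le C\delta^{-2}$. The same bound
holds for $\Pi'$. For small $\eta$ we have $C\delta^{-2}\le s/4\eta$. By the
Schwarz inequality, the sum of Eq.~\ref{term} over labels and sizes is then at
most
\[
e^{sy/\eta}\,\|\psi'\|\,\|\psi\|\prod_{b\in J}\sum_{m\ge1}
e^{-mr_b(1/2\eta-1)} .
\]
Since $r_b\ge\delta$, this proves Eq.~\ref{jumps} for small $\eta$.

Suppose now that $S$ contains $k_{\rm cr}$ crowds and $k_{\rm ch}$ charges.
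Let $Z$ first be the set of cells of its crowds, and use Eq.~\ref{Y1}. On the
range of $P$ we have $Y-y\ge(M/4-C_1/2)k_{\rm cr}\ge k_{\rm cr}$, so
\begin{equation}
\|T[S]\|\le e^{-sk_{\rm cr}/\eta}\prod_{b\in J}e^{-r_b/4\eta}.
\label{cr}
\end{equation}
Next let $Z$ be the set of cells of its charges. For each $z\in Z$ select a
charged cluster of at most $4M$ particles with home $z$, by a rule that
depends only on the electron and hole occupations of the pixels. Record its
pixels and its sign. This splits $P$ into at most
$2^{(1+9/\delta^2)k_{\rm ch}}$ projections, one for each record. For a given
record let $U_\pm$ be the union of the recorded pixels of either sign, and put
\[
\phi(x)=[1-\dist(x,U_+)/\delta]_+-[1-\dist(x,U_-)/\delta]_+ .
\]
Pixels of different clusters are at least $\delta$ apart. Thus $\phi=\pm1$ on
the selected clusters and $\phi=0$ on all other particles, so that
$\rho(\phi)\ge k_{\rm ch}$. Eq.~\ref{Y2} gives $Y-y\ge\lambda k_{\rm ch}/2$.
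For small $\eta$, half of this gain absorbs the number of records, and
\begin{equation}
\|T[S]\|\le e^{-s\lambda k_{\rm ch}/4\eta}\prod_{b\in J}e^{-r_b/4\eta}.
\label{ch}
\end{equation}
The geometric mean of Eqs.~\ref{cr} and \ref{ch} yields Eq.~\ref{onestep},
since $r_b\ge\delta(1+r_b)/2$ for a jump.

The last step is the sum over defects. Inserting $\sum_\xi P_\xi=1$ at each
time expresses $T^\tau$ as a finite sum over histories. These do not have
positive weights, so we use an identity in place of the usual union bound. Let
$\ell_0$ be a lower bound on $\ell(\omega^*)$ for all histories. Put $I(S)=1$
if $\ell(S^*)\ge\ell_0$, and $I(S)=0$ otherwise. M\"obius inversion gives
\[
1=I(\omega)=\sum_{S\subset\omega}\hat I(S),\qquad
\hat I(S)=\sum_{S'\subset S}(-1)^{|S|-|S'|}I(S').
\]
Clearly $|\hat I(S)|\le2^{|S|}$, and $\hat I(S)=0$ if $\ell(S)<\ell_0$. Also
$\hat I(S)=0$ unless $S=S^*$, since adding or removing a defect of
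$S\setminus S^*$ changes no $I(S')$. If $S_t$ is the part of $S$ at time $t$,
then
\[
T^\tau=\sum_S\hat I(S)\,T[S_{\tau-1}]\cdots T[S_0].
\]
By Eq.~\ref{onestep} the norm of this sum is at most
$e^{-\gamma\ell_0/2\eta}\sum_{S=S^*}\prod_{b\in S}v_b$, where
$v_b=2e^{-\gamma(1+r_b)/2\eta}$.

For small $\eta$, the sum of $v_{b'}$ over the defects adjacent to any given
$b$ is at most $C\delta^{-4}e^{-\gamma/2\eta}\le\frac13$. Let $X_b$ be the sum
of $\prod v$ over connected sets containing $b$. Removing $b$ leaves
components that each contain a neighbor of $b$, so
$X_b\le v_b\prod_{b'}(1+X_{b'})$, the product running over those neighbors.
Induction on the largest size allowed for the sets gives $X_b\le3v_b$. Each
component of a set $S=S^*$ contains a root, and therefore
\begin{equation}
\|T^\tau\|\le\exp\Bigl(-\frac{\gamma\ell_0}{2\eta}
+3\sum_{\text{roots }b}v_b\Bigr).
\label{Peierls}
\end{equation}
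Take $\ell_0$ from Eq.~\ref{length}. The sum over roots depends on the sample
but not on $\tau$. Taking the $\tau$th root and letting $\tau\to\infty$, we
find
\begin{equation}
L\ge\frac{\gamma|Q|}{20Ms}=\frac{\lambda|Q|}{160M}
\end{equation}
on the physical space, for all $N_e$ and $N_h$. This is Eq.~\ref{gap}.

The same expansion gives Eq.~\ref{decay}. Let $O$ be the operator in that
equation, so that $\|O\|\le1$ on the physical space. In the present units
$r\ge100$. Since $T\Psi=\Psi$, we may replace $O$ by $T^\tau OT^\tau$ with
$\tau>r$. Histories now run from $-\tau$ to $\tau+1$, and $O$ makes the step
from 0 to 1. In that step $m$ particles pass from the support of the $g_i$ to
that of the $f_i$, and all others keep their pixels. We record jumps in every
step but this one, and crowds and charges at the times $1-\tau,\dots,\tau$.
Eq.~\ref{onestep} bounds each step after $O$, and its adjoint bounds each step
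before $O$.

Regard each transferred particle as two particles, a removed one that exists
up to time 0 and an added one that exists from time 1. Give each an auxiliary
defect of level 1, at time 0, in its own cell. The argument about groups is
unchanged if these particles are treated like jumping ones. Suppose that no
auxiliary defect of a removed particle is connected to one of an added
particle. Consider the charged clusters joined by links to a group containing
a removed particle. Their total charge changes by $m$ units in the step made
by $O$, and is conserved in all other steps. It is therefore nonzero at time
$1-\tau$ or at time $\tau$.

Thus a chain of true defects leads from a removed particle either to an added
particle or to one of these two times. In the first case it spans a distance
$r$, and a chain of length $\ell$ spans at most $8.5(\ell+1)$. In the second
it has at least $\tau-1$ members. Take as roots the defects adjacent to the at
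most four possible auxiliary defects of removed particles. Then
$\ell(\omega^*)\ge r/10$ and $\sum_{\rm roots}v_b\le\frac43$. The derivation
of Eq.~\ref{Peierls} gives
$|\langle\Psi|O|\Psi\rangle|\le e^{4-\gamma r/20\eta}\le e^{-\gamma r/40\eta}$.
In atomic units this is Eq.~\ref{decay}, and the proof is complete.

We turn to the meaning of these bounds. If the ground state has $N\ge1$ pairs,
Eq.~\ref{gap} gives, in atomic units,
\begin{equation}
E(N+1,N)+E(N-1,N)-2E(N,N)\ge2c/d .
\end{equation}
The left side is the exact counterpart of the minimum of the pair excitation
energy $E_k$ computed in Ref.~\cite{ZLHR}. The bound is not a charging energy,
which would vanish for a large sample. Because Eq.~\ref{gap} is linear in
$|Q|$, opposite shifts of the electron and hole chemical potentials by less
than $c/d$ leave the ground state unchanged. Eq.~\ref{decay} excludes a Fermi
surface for $m=1$, and superconducting order within a layer for $m=2$.

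The order $1/d$ cannot be improved. Let $U=W+D(\rho)-N\ge-N$ be the Coulomb
energy of $N$ pairs, in the units of Eq.~\ref{K}. Freezing one particle of
$\Psi$ gives a trial state of charge $\pm1$ for the others. We average over
the $2N$ choices and use $F_1=F_{-1}$ and $F_0\ge-2N\nu$. The result is
\begin{equation}
F_{\pm1}-F_0\le-\frac{F_0+\langle U\rangle}{2N}\le\nu+\tfrac12 .
\end{equation}
The lowest charged excitation therefore lies between $c$ and $\nu+\frac12$ in
units of $e^2/\varepsilon d$.

We now apply the result to the cavity of Ref.~\cite{ZLHR}, with both wells
widened equally and no magnetic field. Let the cavity be a disc in which the
energy of a pair is lowered by $2\nu/d$. Let $\mu=-1/d$, the energy of a free
exciton to leading order in $1/d$. The condition on $\mu$ in Eq.~\ref{hyp}
then holds. In the units of Eq.~\ref{K}, the potential in $\tilde h$ is $-\nu$
in the cavity and zero outside it.

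To see that a droplet forms, place a square lattice of density $\nu/32\pi$ in
the cavity. At each site put an electron and a hole in the same smooth orbital
of radius $\sqrt\eta$. The kinetic energy and $\langle D(\rho)\rangle$ are at
most $C\eta$ per pair, since the mean charge density vanishes at every site.
Since $w$ decreases and $\int w=2\pi$, the energy $W$ per pair is at most
$(\nu/32\pi)\int w(x/4)\,d^2x=\nu$. Each pair thus contributes at most
$-\nu/2$ to $K$. On the other hand, $K$ is at least $-\nu$ times the number of
carriers in the cavity. The ground state therefore has on average at least
half as many carriers there as there are sites. Together with
Eq.~\ref{number}, this bounds the mean pair density of a large cavity:
\begin{equation}
\frac{\nu}{500\,d^2}\le n_{cav}\le\frac{C\nu^2}{d^2}.
\end{equation}
The droplet has the gap of Eq.~\ref{gap} whatever its radius. As $\nu$ is
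arbitrary, $n_{cav}d^2$ may be as large as we please, and may even grow like
$(\ln d)^{1/8}$. An electron is then much closer to other electrons than to
any hole, and yet the fluid remains an insulator.

The result has three limitations. First, Eq.~\ref{GD} requires equal masses
and the same potential in both layers. Second, the constants are far too weak
to reach the value $d=1$ studied in Ref.~\cite{ZLHR}, and the weak pairing
limit $r_s\to0$ is not covered. Third, we have proved that the fluid is
insulating, not that it is Bose condensed. The range of Eq.~\ref{hyp} is
expected to contain an exciton crystal as well as a superfluid.

In summary, the gap to charged excitations predicted by MFT for the
electron-hole double layer is a property of the exact symmetric Coulomb
Hamiltonian at large layer separation. It is of order $e^2/\varepsilon d$ at
any fixed value of $nd^2$, and it does not close as the sample grows. It
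withstands any confinement, disorder or magnetic field that the two layers
share, as long as Eq.~\ref{hyp} holds.

\end{document}
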